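\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\newcommand{\cH}{{\cal H}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cU}{{\cal U}}
\newcommand{\fL}{{\mathfrak L}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\I}{{\mathbb I}}
\newcommand{\hn}{{\sf h}^n}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Dom}{Dom}

\begin{document}
\title{A converse to Weyl's law and recognition of manifolds from a semi-bounded operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L\geqslant 0$ be a self-adjoint operator whose waves travel with speed at most one over a complete separable metric space. Suppose that its eigenvalues obey a law of Weyl type with a real exponent $n>0$ and a `volume' $V$. We prove that $V$ is at least the $n$-dimensional Hausdorff measure of the set which carries the operator, counted with multiplicity. If equality holds, then $n$ is an integer, this set is rectifiable with Euclidean tangent spaces, and on it $L$ has the principal symbol of the Laplacian. On unrectifiable sets the inequality improves by a factor $1+\delta_n$. No doubling, Poincar\'e, curvature or Markov condition is imposed.

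Every symmetric semi-bounded operator with commuting wave projections and a polynomially bounded eigenvalue count has a canonical model of this kind. Hence two unitarily invariant conditions, commutativity and Weyl's law, force an abstract operator to be of Laplace type on a rectifiable Riemannian space. We also find Belishev's wave spectrum for every compact manifold with boundary, and disprove three conjectures about wave spectra.
\end{abstract}
\setcounter{section}{-1}

\section{Introduction}
\subsection{Motivation}
Belishev \cite{B} attached to each symmetric semi-bounded operator $L_0$ a lattice $\fL_{L_0}$ of subspaces filled by waves, and a space $\Omega_{L_0}$ called the wave spectrum. If $L_0$ is known in advance to be the minimal Laplacian of a generic (`simple') compact Riemannian manifold, then $\Omega_{L_0}$ is that manifold. The construction, however, accepts any operator. One may, for instance, fix the eigenvalues of a drum and consider all $L_0$ whose Friedrichs extension has these eigenvalues. Item 33 of \cite{B} asks whether the space so obtained is a manifold, and item 34 asks for a model in which the operator acts locally on it.

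This is the existence side of the inverse problem: {\it how can one tell that an abstract operator comes from Riemannian geometry at all?} The projections onto the elements of $\fL_{L_0}$ must commute. As we shall see, this yields a metric space in which waves have finite speed. But fractal and sub-Riemannian spaces also carry such waves. We show that a single numerical condition rules them out, namely Weyl's law with its classical constant.

\subsection{Content}
Let $N(\lambda)$ be the number of eigenvalues of $L$ in $[0,\lambda^2]$, and let $\omega_n=\pi^{n/2}/(n/2)!$ for real $n>0$. We consider operators with discrete spectrum such that
\begin{equation}\label{W}
N(\lambda)\sim \frac{\omega_n}{(2\pi)^n}\,V\lambda^n\quad(\lambda\to\infty),\qquad 0<V<\infty .
\end{equation}

\noindent$\bullet$\,\,{\bf Converse to Weyl's law} (Theorem \ref{T1}). Let $L$ have unit propagation speed over a metric space $X$. Let $\vol$ be the $n$-dimensional Hausdorff measure of the part of $X$ that carries the Hilbert space, weighted by the fiber dimension (Definition 3). Then
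$$V\ \geqslant\ \vol X+\delta_n\vol(\text{purely unrectifiable part of }X),$$
where $\delta_n>0$ depends on $n$ only. If $V=\vol X$, then $n$ is an integer and the carrier is $n$-rectifiable with Euclidean tangent spaces. Moreover, off a set of Hausdorff measure zero,
$$[[L,f],f]=-2|\nabla f|^2$$
for all bounded Lipschitz $f$. On a smooth manifold this identity is the definition of a Laplace type operator.
\medskip

\noindent$\bullet$\,\,{\bf Wave model} (Theorems \ref{T2} and \ref{T3}). If $\fL_{L_0}$ is commutative and $N$ grows at most polynomially, then $L_0$ has a canonical local model of unit speed over a complete separable metric space. When this space is compact, it is the wave spectrum. Thus the volume is a unitary invariant of $L_0$, and the previous result applies. In particular, a `drum' with a commutative lattice and the eigenvalues of a manifold $\Omega$ has volume at most that of $\Omega$, and it is Riemannian in the above sense if this bound is attained.
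\medskip

\noindent$\bullet$\,\,{\bf Arbitrary manifolds} (Theorem \ref{T4}). The wave spectrum of a compact manifold is the base of its coarsest submetry compatible with the boundary. The manifold is simple exactly when the Hausdorff measure of its wave spectrum equals $V$. The conjectures in items 29, 31 and 35 of \cite{B} are false.

\subsection{Comments}
$\bullet$\,\,Wave models have been constructed for Sturm--Liouville operators \cite{BS1} and for metric spaces given beforehand \cite{BS2}. Conditions under which $L_0$ is a Schr\"odinger operator on a half-line appear in \cite{B24}. Commutation of wave projections was used in \cite{BV} to characterize the data of a potential in a known domain. In noncommutative geometry the analogous question is answered by Connes' reconstruction theorem \cite{Con}. It produces a smooth manifold, from axioms that include regularity, finiteness and orientability.

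Weyl's law has been derived from curvature bounds for many nonsmooth spaces \cite{AHT,ZZ}; see \cite{DHPW} for its failure. Comparisons of $N$ with covering numbers, without sharp constants, are given in \cite{Pes}. The closest rigidity theorem is that of Carron and Tewodrose \cite{CT}: a Dirichlet space whose heat kernel is the Euclidean Gaussian at all pairs of points and all times is $\R^n$. They also prove stability under two-sided pointwise bounds. Our hypothesis concerns only the leading coefficient of the trace.
\medskip

\noindent$\bullet$\,\,We use several known tools. Band-limited functions of $\sqrt L$ come from \cite{CGT}, and the particular function we take is the one behind Tur\'an's extremal problem for the ball \cite{Gor}. Convergence in varying Hilbert spaces follows \cite{KS}. Step 2 of Lemma \ref{L3} is a short proof of the case of \cite{CT} that we need. The passage from derivations to rectifiability rests on the theorems of Schioppa \cite{Sch} and of Bate and Weigt \cite{BW}, stated in item 7.
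\medskip

\noindent$\bullet$\,\,The word `Riemannian' is meant almost everywhere. Smoothness cannot follow from the equality $V=\vol X$ (item 14), so we do not obtain a characterization of smooth manifolds. Noncommutative lattices are not treated.

\section{Operators of unit speed}
\subsection{Basic objects}
{\bf 1. Unit speed.}\,\,Let $(X,d)$ be a complete separable metric space. We write $B(x,r)$ for closed balls and $\Lip=\Lip(X)$ for the algebra of bounded real Lipschitz functions. The Hausdorff measure $\hn$ is built from the set function $\omega_n({\rm diam}/2)^n$.

Let $P$ be a projection-valued Borel measure on $X$ in a separable complex Hilbert space $\cH$, with $P(X)=\I$. A bounded Borel function $f$ is identified with $\int f\,dP$. For a self-adjoint $L\geqslant0$ put $C(t):=\cos t\sqrt L$. Let $\cE$ be the closed form of $L$, with $\cE(u):=\cE(u,u)$ equal to $\infty$ off its domain.
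\smallskip

{\bf Definition 1.}\,\,$L$ has {\it unit speed} over $X$ if $P(A)C(t)P(A')=0$ for all Borel sets with $\dist(A,A')>|t|$.
\bigskip

\noindent{\bf 2. Symbol.}\,\,Such an operator is automatically a differential operator of order at most two, in the following sense.

\begin{lemma}\label{L1}
Let $L$ have unit speed. There is a symmetric real-bilinear map $S$ from $\Lip\times\Lip$ to the bounded self-adjoint operators commuting with $P$ that has the following properties, where $S(f):=S(f,f)$.

\noindent{\rm(i)} $f$ and $e^{if}$ preserve $\Dom\cE$, one has $S(f,g)=-\frac12[[L,f],g]$ in the sense of forms, and
\begin{equation}\label{ims}
\cE(e^{if}u)+\cE(e^{-if}u)=2\cE(u)+2(S(f)u,u).
\end{equation}
{\rm(ii)} $0\leqslant S(f)\leqslant K^2\I$ if $f$ is $K$-Lipschitz.

\noindent{\rm(iii)} $S(fh,g)=fS(h,g)+hS(f,g)$. If $f_j\to f$ pointwise with bounded suprema and Lipschitz constants, then $S(f_j,g)\to S(f,g)$ weakly.

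\noindent{\rm(iv)} If $f=0$ on a Borel set $A$, then $S(f,g)P(A)=0$.
\end{lemma}
{\bf Proof.}\,\,Let $f\in\Lip$ be $K$-Lipschitz and $t>0$. The entire function $\Phi(z)=e^{-izf}C(t)e^{izf}$ has norm at most $1$ for real $z$. Put $P_j=P(\{j\varepsilon\leqslant f<(j+1)\varepsilon\})$; only finitely many of these are nonzero. The block $P_j\Phi(z)P_l$ vanishes if $(|j-l|-1)\varepsilon>Kt$, and otherwise its norm is at most $e^{(Kt+3\varepsilon)|z|}$. So $\Phi$ has exponential type at most $Kt$, and Bernstein's inequality gives $\|\Phi^{(j)}(z)\|\leqslant(Kt)^j$ for real $z$.

Put $L_t=2t^{-2}(\I-C(t))$ and $S_t(f,g)=-\frac12[[L_t,f],g]$. Then $L_t\geqslant0$, and $(L_tu,u)\to\cE(u)$ as $t\to0$ for every $u\in\cH$. The bounds on $\Phi''$ and $\Phi'''$ give $\|S_t(f,f)\|\leqslant K^2$ and, in norm,
$$[S_t(f,f),f]=O(t),\qquad e^{-if}L_te^{if}+e^{if}L_te^{-if}=2L_t+2S_t(f,f)+O(t).$$
The second relation shows that $e^{\pm if}$ preserve $\Dom\cE$, that $S_t(f,f)$ has a weak limit $S(f)$, and that (\ref{ims}) holds. Replacing $f$ by $zf$ in (\ref{ims}) and letting $z\to\infty$ gives $S(f)\geqslant0$. By polarization, $S_t(f,g)$ has a weak limit $S(f,g)$.

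The expression $[S_t(f,g),h]$ is symmetric and trilinear in $f,g,h$, so it is $O(t)$ by polarization. Hence $S(f,g)$ commutes with $\Lip$, and therefore with $P$. The product rule follows from $S_t(fh,g)=fS_t(h,g)+S_t(f,g)h$.

If $|f|\leqslant\frac12$, then $f=\sin g$ with $g=\arcsin f\in\Lip$. So by (\ref{ims}) every $f\in\Lip$ acts boundedly on $\Dom\cE$, with a bound in terms of its supremum and Lipschitz constant. Letting $t\to0$ we obtain
$$2(S(f,g)u,v)=\cE(fu,gv)+\cE(gu,fv)-\cE(fgu,v)-\cE(u,fgv).$$
This completes (i). It also completes (iii), since $f_ju\to fu$ weakly in $\Dom\cE$.

For (iv), put $f_\varepsilon=f-\max(-\varepsilon,\min(f,\varepsilon))$ and $h=(1-|f|/\varepsilon)_+$. Then $hf_\varepsilon=0$, while $h=1$ and $f_\varepsilon=0$ on $A$. The product rule gives $S(f_\varepsilon,g)P(A)=0$, and we let $\varepsilon\to0$.\,\,$\square$

\subsection{Volume}
{\bf 3. A band-limited function.}\,\,In the rest of this section $L$ has unit speed and satisfies (\ref{W}). Put
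$$F(s):=(n/2)!\,(2/s)^{n/2}J_{n/2}(s)=c_n\int_{-1}^1(1-\tau^2)^{\frac{n-1}2}\cos s\tau\,d\tau,\qquad T_r:=F(r\sqrt L).$$
For the Laplacian in $\R^n$, the operator $T_r$ takes averages over balls of radius $r$. In general $T_r\to\I$ strongly as $r\to0$, and $P(A)T_rP(A')=0$ if $\dist(A,A')>r$.

We have $F(s)^2=O((1+s)^{-n-1})$. Also $\int_0^\infty F^2\,d(s^n)=(2\pi)^n\omega_n^{-2}$, because $\int_0^\infty J_{n/2}(s)^2s^{-1}ds=1/n$. So (\ref{W}) gives, for the Hilbert--Schmidt norm,
\begin{equation}\label{trace}
\lim_{r\to0}\omega_nr^n\|T_r\|_2^2=V,\qquad r^n\|T_r\|_2^2\leqslant {\rm const}\,(1+r)^n\quad(r>0).
\end{equation}

\noindent{\bf 4. Pieces.}\,\,By multiplicity theory we may take $\cH=\bigoplus_iL_2(X_i,\nu)$, where $X=X_1\supseteq X_2\supseteq\dots$ are Borel sets, $\nu$ is a finite measure, and $P$ acts by indicators. We call the summands {\it sheets}. The {\it multiplicity} is $m:=\sum_i 1_{X_i}$.
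\smallskip

{\bf Definition 2.}\,\,A {\it piece} of the $i$-th sheet is a compact set $Z\subseteq X_i$ with a finite nonzero measure $\mu$ equivalent to $\nu|_Z$, such that the ratios $\theta_r(x):=\mu(B(x,r))/\omega_nr^n$ satisfy
$$\sup_{r>0}\,\sup_Z\theta_r\leqslant2,\qquad \limsup_{r\to0}\,\sup_Z\theta_r\leqslant1.$$

Pieces of different sheets are regarded as disjoint. Suppose that a finite measure $\mu$ is equivalent to $\nu|_E$, where $E\subseteq X_i$, and that its upper density $\limsup_{r\to0}\theta_r$ is at most $1$ a.e. Then $E$ is a finite disjoint union of pieces, up to a set of arbitrarily small $\mu$-measure. To see this, apply Egorov's theorem and pass to compact subsets of small diameter.

For a piece, multiplication by $(d\mu/d\nu)^{1/2}$ identifies $L_2(Z,\mu)$ with a subspace of its sheet. Let $Q$ be the projection onto this subspace. Let $M_r$ be the operator on $L_2(Z,\mu)$ with kernel $1_{\{d\leqslant r\}}/\omega_nr^n$, extended by zero to $\cH$. Define
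$$\varepsilon_Z(r)^2:=\frac{\omega_nr^n}{\mu(Z)}\,\|T_rQ-M_r\|_2^2,\qquad e_Z(r)^2:=\int_0^\infty\varepsilon_Z(\rho r)^2e^{-\rho}d\rho .$$

\begin{lemma}\label{L2}
For every finite family of disjoint pieces $(Z_j,\mu_j)$,
$$\limsup_{r\to0}\sum_j\mu_j(Z_j)\,e_{Z_j}(r)^2\leqslant V-\sum_j\mu_j(Z_j).$$
\end{lemma}
{\bf Proof.}\,\,Consider one piece. The kernel of $QT_rQ$ vanishes a.e. on $\{d>r\}$, since this set is a countable union of products of sets at distance greater than $r$. The kernel of $M_r$ is constant on the remaining part of $Z\times Z$. Hence, as $r\to0$,
\begin{equation}\label{two}
\begin{split}
\omega_nr^n(T_rQ,M_r)_2&=(T_r1_Z,1_Z)=\mu(Z)+o(1),\\
\omega_nr^n\|M_r\|_2^2&=\int\theta_r\,d\mu\leqslant\mu(Z)+o(1).
\end{split}
\end{equation}
Therefore $\mu(Z)\varepsilon_Z(r)^2\leqslant\omega_nr^n\|T_rQ\|_2^2-\mu(Z)+o(1)$. Sum over the pieces, and use $\sum_j\|T_rQ_j\|_2^2\leqslant\|T_r\|_2^2$ and (\ref{trace}). This proves the claim with $\varepsilon_{Z_j}$ in place of $e_{Z_j}$. Since $\varepsilon_Z(r)^2=O((1+r)^n)$, Fatou's lemma allows us to integrate in $\rho$.\,\,$\square$

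\begin{proposition}\label{P1}
There is a Borel set $Y\subseteq X$ on which $P$ and $\hn$ have the same null sets, and such that $P|_{X\setminus Y}$ is concentrated on an $\hn$-null set. Moreover, $\int_Ym\,d\hn\leqslant V$.
\end{proposition}
{\bf Proof.}\,\,We use two facts valid in any metric space \cite[2.10.19]{Fed}. First, the set where the upper density of $\nu$ exceeds $c>0$ has $\hn$-measure at most $\nu(X)/c$. Second, if $\hn(E)<\infty$, then the upper density of $\hn|_E$ is at most $1$ a.e.

Let $E_0$ be the set where $\nu$ has upper density zero. If $\nu(E_0)>0$, large multiples of $\nu|_{E_0}$ give families of pieces of arbitrarily large total mass, contrary to Lemma \ref{L2}. So $\nu$ is concentrated on a set of $\sigma$-finite $\hn$-measure, and the Lebesgue decomposition gives $Y$. By the second fact, the subsets of $Y\cap X_i$ of finite measure are exhausted by pieces with $\mu=\hn|_Z$. Lemma \ref{L2} now gives the inequality.\,\,$\square$
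\medskip

The set $Y$ is unique up to an $\hn$-null set.
\smallskip

{\bf Definition 3.}\,\,$Y$ is called the {\it carrier}, and $\vol A:=\int_{A\cap Y}m\,d\hn$ is called the {\it volume} of $A$.
\smallskip

If $\cH=L_2(X,\nu)$ with $\nu$ equivalent to $\hn$, then $\vol=\hn$. From now on all pieces lie in $Y$ and carry the measure $\mu=\hn|_Z$.

\section{Converse to Weyl's law}
\subsection{Blow-up}
{\bf 5. Gaussian kernels.}\,\,For a piece $Z$, let $G_t$ be the operator on $L_2(Z,\mu)$ with kernel $g_t(x,y)=(4\pi t)^{-n/2}e^{-d(x,y)^2/4t}$, extended by zero. Put $w(\rho)=\frac12\omega_n(4\pi)^{-n/2}\rho^{n+1}e^{-\rho^2/4}$. Then
$$G_t=\int_0^\infty M_{\rho\sqrt t}\;w(\rho)\,d\rho,\qquad e^{-tL}=\int_0^\infty T_{\rho\sqrt t}\;w(\rho)\,d\rho .$$
The first formula is elementary. The second is Weber's integral
$$\int_0^\infty J_\alpha(s\rho)\rho^{\alpha+1}e^{-\rho^2/4}d\rho=2^{\alpha+1}s^\alpha e^{-s^2}$$
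with $\alpha=n/2$. Subtracting the two formulas and applying the Cauchy--Schwarz inequality, we get
\begin{equation}\label{heat}
r^n\|e^{-tr^2L}Q-G_{tr^2}\|_2^2\leqslant c(n,t)\,\mu(Z)\,e_Z(r)^2 .
\end{equation}
Next, by (\ref{two}) and Definition 2,
$$\int|1-\theta_r|\,d\mu=\omega_nr^n(T_rQ-M_r,M_r)_2+o(1)\leqslant\sqrt2\,\mu(Z)\varepsilon_Z(r)+o(1).$$
So the function $b_r:=\int_0^\infty|1-\theta_{\rho r}|e^{-\rho}d\rho$ satisfies
\begin{equation}\label{dens}
\int b_r\,d\mu\leqslant\sqrt2\,\mu(Z)\,e_Z(r)+o(1)\qquad(r\to0).
\end{equation}

To {\it rescale by} $r$ means to replace $d,L,\mu$ by $d/r,\ r^2L,\ r^{-n}\mu$. This preserves unit speed and takes pieces to pieces. For $x\in Z$, consider after such a rescaling the countably many numbers
$$b_1(x),\qquad\int_{B(x,R)}b_1\,d\mu,\qquad\|(e^{-tL}Q-G_t)P(B(x,R))\|_2^2,$$
where $R\in\mathbb N$ and $t>0$ is rational. List them once and for all as $\beta_1,\beta_2,\dots$, and put $\beta_Z(x,r):=\sum_j2^{-j}\min(1,\beta_j)$.

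By Fubini's theorem, the bound $\theta_R\leqslant2$, (\ref{heat}) and (\ref{dens}), the mean of $\beta_j$ over $Z$ is at most $c(n,j)(e_Z(r)+e_Z(r)^2)+o(1)$. Thus for each $\eta>0$ there is $\delta(n,\eta)>0$ such that, for every piece $Z$ and all $r$ below a threshold depending on $Z$ and $\eta$,
\begin{equation}\label{good}
e_Z(r)\leqslant\delta(n,\eta)\quad\Longrightarrow\quad\int_Z\beta_Z(x,r)\,d\mu(x)\leqslant\eta\,\mu(Z).
\end{equation}

\noindent{\bf 6. The limit.}\,\,On $L_2(Z,\mu)$ the operator $QS(f,g)Q$ commutes with all multiplications. So it is multiplication by a real function, which we denote by $s(f,g)$. We write $s(f):=s(f,f)$.

\begin{lemma}\label{L3}
For $k=1,2,\dots$ let $L_k$ be an operator of unit speed over $X_k$, let $(Z_k,\mu_k)$ be a piece, and let $x_k\in Z_k$ satisfy $\beta_{Z_k}(x_k,1)\to0$. Then $n$ is an integer, and the following hold along a subsequence.

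\noindent{\rm(a)} There are Borel sets $Z_k'\subseteq Z_k$ containing $x_k$, with $\mu_k(B(x_k,R)\setminus Z_k')\to0$ for all $R$. They embed isometrically into one proper metric space ${\bf W}$, in such a way that the $x_k$ converge and the $Z_k'$ converge, locally in the Hausdorff sense, to an isometric copy $W$ of Euclidean $\R^n$.

\noindent{\rm(b)} Let $f_k\in\Lip(X_k)$ have bounded Lipschitz constants. Suppose that $f_k-f\to0$ uniformly on bounded parts of $Z_k'$, where $f\in C({\bf W})$ is affine on $W$. If $c$ is a constant with $\int_{B(x_k,R)}|s(f_k)-c|\,d\mu_k\to0$ for all $R$, then $c\geqslant|\nabla f|^2$.

\noindent{\rm(c)} For large $k$ there are $f^1,\dots,f^n\in\Lip(X_k)$ such that the matrix $(s(f^i,f^j))$ is invertible on a subset of $Z_k$ of positive measure.
\end{lemma}
{\bf Proof.}

\noindent{\bf 1.}\,\,{\it Compactness.} Put $Z_k'=\{b_1\leqslant\eta_k\}$. If $\eta_k\to0$ slowly enough, the first assertion of (a) holds by Chebyshev's inequality. Since $\rho^n\theta_\rho$ is monotone in $\rho$, we have $\theta_\rho\to1$ uniformly on $Z_k'$ for each $\rho>0$. Together with $\theta_R\leqslant2$, this bounds the size of separated subsets of $Z_k'\cap B(x_k,R)$ uniformly in $k$. Gromov's compactness theorem gives ${\bf W}$ and a closed limit set $W$. We may assume that $\mu_k|_{Z_k'}$ converges vaguely to a measure $\mu_\infty$ on $W$. Then
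\begin{equation}\label{unif}
\mu_\infty(B(y,\rho))=\omega_n\rho^n\qquad(y\in W,\ \rho>0).
\end{equation}

For $\varphi\in C_c({\bf W})$ put $\iota_k\varphi:=\varphi1_{Z_k'}\in L_2(Z_k,\mu_k)\subseteq\cH_k$. Let $v_k\in\cH_k$ and $v\in L_2(W,\mu_\infty)$. We write $v_k\to v$ if for every $\varepsilon>0$ there is a $\varphi$ with $\|v-\varphi\|<\varepsilon$ and $\limsup\|v_k-\iota_k\varphi\|<\varepsilon$. This convergence respects linear combinations and inner products.

Let $G_t^\infty$ be the operator with kernel $g_t$ on $L_2(W,\mu_\infty)$; it is bounded by (\ref{unif}). For rational $t$, the hypothesis gives $\|e^{-tL_k}\iota_k\varphi-G_t\iota_k\varphi\|\to0$. The function $G_t\iota_k\varphi$ is $O(e^{-d(x_k,\cdot)^2/8t})$ uniformly in $k$. On bounded parts of $Z_k'$ it differs by a uniform $o(1)$ from the continuous function $\int g_t(\cdot,y)\varphi(y)\,d\mu_\infty(y)$. Hence $e^{-tL_k}\iota_k\varphi\to G_t^\infty\varphi$. As the $e^{-tL_k}$ are contractions,
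\begin{equation}\label{semi}
v_k\to v\quad\Longrightarrow\quad e^{-tL_k}v_k\to G_t^\infty v\qquad(t>0\text{ rational}).
\end{equation}

\noindent{\bf 2.}\,\,{\it The limit is Euclidean.} By (\ref{semi}), $G_t^\infty\geqslant0$ and $(G_t^\infty)^2=G_{2t}^\infty$. So the continuous kernels $e^{-d^2/4t}$ are positive definite on $W$. By Schoenberg's theorem \cite{Scho}, $W$ is isometric to a closed subset of a real Hilbert space. Let $z_0$ be the midpoint of $x,y\in W$. By the parallelogram law, the identity $\int g_t(x,z)g_t(z,y)\,d\mu_\infty(z)=g_{2t}(x,y)$ becomes
$$\int_We^{-|z-z_0|^2/2t}\,d\mu_\infty(z)=(2\pi t)^{n/2}.$$
If $z_0\notin W$, the left side would decay exponentially as $t\to0$. Thus $W$ is convex. By (\ref{unif}) its Hausdorff dimension is $n$. Therefore $n$ is an integer and $W$ is a closed convex subset of $\R^n$. By (\ref{unif}) and differentiation of measures, $\mu_\infty$ is Lebesgue measure on $W$. Now (\ref{unif}) excludes boundary points, so $W=\R^n$. This proves (a), and $G_t^\infty$ is the usual heat semigroup.
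\smallskip

\noindent{\bf 3.}\,\,{\it Energies.} Put $\cE_\infty(v)=\int_W|\nabla v|^2$. From $\cE_k(v_k)\geqslant t^{-1}((\I-e^{-tL_k})v_k,v_k)$ and (\ref{semi}) we get $\liminf\cE_k(v_k)\geqslant\cE_\infty(v)$ whenever $v_k\to v$.

Call a sequence $v_k\to v$ {\it exact} if $\|v\|=1$ and $\cE_k(v_k)\to\cE_\infty(v)<\infty$. Exact sequences exist. Indeed, the convex functions $t\mapsto(e^{-tL_k}\iota_k\varphi,\iota_k\varphi)$ converge to a smooth function on $(0,\infty)$, so their derivatives at $t=2$ converge. Hence $e^{-L_k}\iota_k\varphi$ is exact if $\|G_1^\infty\varphi\|=1$.

Let $v_k\to v$ be exact, and let $f_k$ converge to $f$ as in the first two sentences of (b). Then $e^{\pm if_k}v_k\to e^{\pm if}v$. Formula (\ref{ims}) and its Euclidean counterpart give
$$\sum_\pm\left[\cE_k(e^{\pm if_k}v_k)-\cE_\infty(e^{\pm if}v)\right]=2(S(f_k)v_k,v_k)-2|\nabla f|^2+o(1).$$
Each bracket has a nonnegative lower limit. Put $\sigma_k:=|Q_kv_k|^2\mu_k$. Since $\|v_k-Q_kv_k\|\to0$, the mass of $\sigma_k$ tends to $1$, and $(S(f_k)v_k,v_k)=\int s(f_k)\,d\sigma_k+o(1)$. Consequently
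\begin{gather}
\liminf\int s(f_k)\,d\sigma_k\geqslant|\nabla f|^2,\label{low}\\
\int s(f_k)\,d\sigma_k\to|\nabla f|^2\ \Longleftrightarrow\ \text{both sequences }e^{\pm if_k}v_k\text{ are exact}.\label{iff}
\end{gather}
Under the last hypothesis of (b) we have $\int s(f_k)\,d\sigma_k\to c$, because the $s(f_k)$ are uniformly bounded and $v_k$ is approximated by vectors $\iota_k\varphi$. So (\ref{low}) proves (b).
\smallskip

\noindent{\bf 4.}\,\,{\it Coordinates.} For $a\in\R^n$, extend the function $y\mapsto a\cdot y$ from $W$ to an $|a|$-Lipschitz function on ${\bf W}$. Restrict it to $Z_k'$, and extend again to a bounded $|a|$-Lipschitz function $f_k^a$ on $X_k$. By Lemma \ref{L1}, $s(f_k^a)\leqslant|a|^2$. So (\ref{low}) gives $s(f_k^a)\to|a|^2$ in $L_1(\sigma_k)$. By (\ref{iff}), multiplication by $e^{\pm if_k^a}$ takes {\it every} exact sequence to an exact one.

The same is then true of $e^{\pm ih_k}$, where $h_k=f_k^{a+a'}-f_k^a-f_k^{a'}$. The limit of $h_k$ vanishes on $W$, so (\ref{iff}) gives $s(h_k)\to0$ in $L_1(\sigma_k)$. By the Cauchy--Schwarz inequality for the nonnegative form $s$,
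$$s(f_k^a+f_k^{a'})=s(f_k^{a+a'}-h_k)\to|a+a'|^2\quad\text{in }L_1(\sigma_k).$$
Hence $s(f_k^a,f_k^{a'})\to a\cdot a'$ in $L_1(\sigma_k)$. Letting $a,a'$ run over the standard basis, we obtain (c).\,\,$\square$

\subsection{Rigidity}
{\bf 7. Rectifiable sets.}\,\,For integer $n$, a set is {\it $n$-rectifiable} if countably many Lipschitz images of subsets of $\R^n$ cover it up to an $\hn$-null set. Since $\hn(Y)<\infty$, the carrier splits into a rectifiable set and a set $Y_{\rm u}$ with no rectifiable subset of positive measure. For noninteger $n$ we put $Y_{\rm u}:=Y$. We need two known results.
\smallskip

\noindent{\bf R1.}\,\,Let $E\subseteq X$ be Borel with $\hn(E)<\infty$. A {\it derivation} is a bounded linear map $D:\Lip\to L_\infty(E,\hn)$ which satisfies the product rule and sends bounded, pointwise convergent sequences in $\Lip$ to weak* convergent ones. {\it If there are derivations $D_1,\dots,D_n$ and functions $f^1,\dots,f^n\in\Lip$ with $D_if^j=\delta_{ij}$, then $E$ is $n$-rectifiable.} Indeed, by Schioppa \cite{Sch}, $\hn|_E$ then has an Alberti representation in the $(f^1,\dots,f^n)$-direction of any prescribed cone, and hence has $n$ independent ones. By Bate and Weigt \cite[Theorem 1.1]{BW}, a Borel set of finite $\hn$-measure in a complete metric space with this property is $n$-rectifiable.
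\smallskip

\noindent{\bf R2} (Kirchheim \cite{Kir}).\,\,A rectifiable set is, up to a null set, a countable union of bi-Lipschitz images $\psi(K)$ of compact sets $K\subset\R^n$. For a.e. $z\in K$ there is a norm $\|\cdot\|_z$ such that
\begin{equation}\label{md}
d(\psi(y),\psi(y'))=\|y-y'\|_z+o(|y-z|+|y'-z|),\qquad y,y'\in K .
\end{equation}
The space $(\R^n,\|\cdot\|_z)$ is the {\it tangent space} at $\psi(z)$. For $f\in\Lip$, we denote by $|\nabla f|(\psi(z))$ the dual norm of the differential of $f\circ\psi$ at $z$. It is defined a.e.
\bigskip

\noindent{\bf 8. The main inequality.}

\begin{theorem}\label{T1}
For each real $n>0$ there is $\delta_n>0$ with the following property. Let $L$ have unit speed over a complete separable metric space $X$ and satisfy $(\ref{W})$.

\noindent{\rm(i)} One has $V\geqslant\vol X+\delta_n\vol Y_{\rm u}$.

\noindent{\rm(ii)} If $V=\vol X$, then $n$ is an integer, the carrier $Y$ is $n$-rectifiable, almost all its tangent spaces are Euclidean, and
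$$[[L,f],f]\,P(Y)=-2|\nabla f|^2P(Y)\qquad\text{for all }f\in\Lip .$$
\end{theorem}
{\bf Proof.}\,\,(i) Suppose that no $\delta_n$ works, and put $\kappa_k=\delta(n,1/k)$. For each $k$ there is an operator with $V-\vol X<\kappa_k^2\vol Y_{\rm u}$. By Proposition \ref{P1}, $\vol Y_{\rm u}>0$. Choose finitely many disjoint pieces, each lying in $Y_{\rm u}$ or in $Y\setminus Y_{\rm u}$, such that
$$V-\sum_j\hn(Z_j)<\kappa_k^2\sum_{Z_j\subseteq Y_{\rm u}}\hn(Z_j).$$
By Lemma \ref{L2}, for each small $r$ one of the pieces $Z\subseteq Y_{\rm u}$ has $e_Z(r)\leqslant\kappa_k$. If $r$ is small enough, (\ref{good}) gives a point $x\in Z$ with $\beta_Z(x,r)\leqslant1/k$.

Rescale by this $r$, and apply Lemma \ref{L3} to the sequence so obtained. Then $n$ is an integer. For large $k$, the matrix $(s(f^i,f^j))$ has a bounded inverse $(a_{ij})$ on a set $E\subseteq Z$ of positive measure. By Lemma \ref{L1}, the maps $D_i=\sum_la_{il}\,s(\,\cdot\,,f^l)$ are derivations, and $D_if^j=\delta_{ij}$ on $E$. By R1, $E$ is rectifiable. This contradicts $E\subseteq Y_{\rm u}$.
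\smallskip

(ii) By (i), $\vol Y_{\rm u}=0$, while $\vol Y=V>0$. So $n$ is an integer and $Y$ is rectifiable. Every piece belongs to disjoint families of total mass arbitrarily close to $V$. Hence Lemma \ref{L2} gives $e_Z(r)\to0$ for every piece $Z$.

Fix $f\in\Lip$ and a piece of the form $Z=\psi(K)$ as in R2. By (\ref{good}) there are $r_k\to0$ such that $\beta_Z(x,r_k)\to0$ for a.e. $x\in Z$. Take such a point $x=\psi(z)$. We may assume that (\ref{md}) holds, and that $z$ is a density point of $K$, a point of differentiability of $f\circ\psi$, and a Lebesgue point of $s(f)\circ\psi$. Apply Lemma \ref{L3} to the rescalings by $r_k$, with $x_k=x$.

The measure $\mu$ is comparable to the image under $\psi$ of Lebesgue measure. So the sets $\{y:\psi(z+r_ky)\in Z_k'\}$ become dense in every ball of $\R^n$. By (\ref{md}) and the bi-Lipschitz property, the maps $y\mapsto\psi(z+r_ky)$ converge along a subsequence to an isometry of $(\R^n,\|\cdot\|_z)$ onto $W$. By the Mazur--Ulam theorem it is affine, so $\|\cdot\|_z$ is Euclidean. The functions $f_k=(f-f(x))/r_k$ converge to the differential of $f\circ\psi$, carried to $W$ by this isometry. The symbol of $r_k^2L$ at $f_k$ equals $S(f)$. So Lemma \ref{L3}(b) gives
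\begin{equation}\label{ge}
s(f)\geqslant|\nabla f|^2\quad\text{a.e. on }Z.
\end{equation}

For the opposite bound, note that $\limsup_{Z\ni y\to x}|f(y)-f(x)|/d(x,y)\leqslant|\nabla f|(x)$ a.e. on $Z$. So for $c>0$ the set $Z\cap\{|\nabla f|<c\}$ is, up to a null set, a countable union of Borel sets $A$ on which $f$ is $c$-Lipschitz. On each $A$ the function $f$ agrees with a $c$-Lipschitz element of $\Lip$. Lemma \ref{L1}(ii),(iv) gives $S(f)P(A)\leqslant c^2P(A)$.

Thus the operator $|\nabla f|^2-S(f)$ is nonnegative on $P(Y)\cH$. By (\ref{ge}) its compression to $L_2(Z,\mu)$ vanishes, so it annihilates $L_2(Z,\mu)$. These subspaces span $P(Y)\cH$.\,\,$\square$

\section{Wave model}
\subsection{Wave lattices}
{\bf 9. Definitions.}\,\,We recall the objects of \cite{B}. Let $L_0$ be a closed, densely defined, positive definite symmetric operator in $\cH$ with nonzero defect indexes, and let $L$ be its Friedrichs extension. The {\it inflation} of a subspace $\cA$ is
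$$\cA^t:=\overline{\rm span}\,\{C(s)a\,|\,\,a\in\cA,\ |s|\leqslant t\}.$$
In \cite{B} it is defined as the closure of the set of states reached at time $t$ by the system $v_{tt}+Lv=h$ with $\cA$-valued $h$. The definitions agree, since both subspaces have the orthogonal complement $\{u\,|\,\,C(s)u\perp\cA\text{ for }|s|\leqslant t\}$. From $2C(s)C(t)=C(s+t)+C(s-t)$, self-adjointness and strong continuity we get
\begin{equation}\label{infl}
(\cA^s)^t=\cA^{s+t},\qquad\cA^t\perp\cB\Leftrightarrow\cA\perp\cB^t,\qquad\cA^t=\bigvee_{s<t}\cA^s\ \ (t>0).
\end{equation}

A {\it wave lattice} is a nonempty family of subspaces that is stable under closed sums, orthogonal complements and inflations. It is {\it commutative} if the projections onto its elements commute; it is then a Boolean algebra. Let $\cU^t$ be the closure of the set of vectors
$$h(t)-\int_0^tL^{-1/2}\sin[(t-s)L^{1/2}]\,h''(s)\,ds,$$
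where $h$ is smooth, takes values in ${\rm Ker}\,L_0^*$ and vanishes near $0$. These are the waves sent from the `boundary'. The smallest wave lattice containing all $\cU^t$ is $\fL_{L_0}$.

Given a wave lattice $\fL$, close the set of functions $t\mapsto\cA^t$, $\cA\in\fL$, under pointwise strong convergence of projections. We identify functions that agree off a countable set of $t$. The minimal nonzero elements of the closure are called {\it atoms}, and they form the {\it wave spectrum}. For $\fL_{L_0}$ it is denoted by $\Omega_{L_0}$. The {\it interaction time} of atoms $\alpha,\beta$ is the larger of the number $\inf\{t\,|\,\,\alpha(t)\cap\beta(\varepsilon)\ne0\text{ for all }\varepsilon>0\}$ and the same number with $\alpha,\beta$ interchanged.

\subsection{Construction of the model}
{\bf 10. Points from eigenvalues.}

\begin{theorem}\label{T2}
Let $\fL$ be a commutative wave lattice. Let $L$ have discrete spectrum with $N(\lambda)=O(\lambda^n)$ for some $n$. The pair $(L,\fL)$ canonically determines a complete separable metric space $X$, with infinite distances allowed, and a projection-valued measure $P$ on $X$ with full support, such that:

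\noindent{\rm(i)} $L$ has unit speed over $X$. In particular, $L$ and $L_0$ do not enlarge supports.

\noindent{\rm(ii)} For each nonzero $\cA\in\fL$ there is a closed set $K_\cA\subseteq X$ such that $\cA^t=P(\{\dist(\cdot,K_\cA)<t\})\cH$ for all $t>0$.

\noindent{\rm(iii)} If $X$ is compact, it is isometric to the wave spectrum endowed with the interaction time.
\end{theorem}
{\bf Proof.}

\noindent{\bf 1.}\,\,Let $\Sigma$ be the Stone space of $\fL$, that is, the compact space of its ultrafilters. We identify $\cA\in\fL$ with the clopen set $\{p\,|\,\,\cA\in p\}$. The projections onto the elements of $\fL$ define a representation of $C(\Sigma)$, and hence extend to a regular projection-valued measure $\hat P$ on $\Sigma$. Let $\hat\nu$ be a finite Radon measure with the same null sets. Put
$$\dist(\cA,\cB):=\inf\{t\,|\,\,\cA^t\not\perp\cB\},\qquad d(p,q):=\sup_{\cA\in p,\ \cB\in q}\dist(\cA,\cB).$$
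The function $d$ is lower semicontinuous, vanishes on the diagonal, and is symmetric by (\ref{infl}). An element that meets all members of an ultrafilter belongs to it. Therefore
\begin{equation}\label{ball}
B(p,r):=\{q\,|\,\,d(p,q)\leqslant r\}=\bigcap_{\cA\in p,\ t>r}\cA^t .
\end{equation}
Together with $(\cA^s)^t=\cA^{s+t}$, this gives the triangle inequality.

Let $E,E'\subseteq\Sigma$ be compact, with $d>|t|$ on $E\times E'$. Then $E\times E'$ is covered by finitely many rectangles $\cA\times\cB$ with $\cA^{|t|}\perp\cB$. Hence
\begin{equation}\label{speed}
\hat P(E)C(t)\hat P(E')=0.
\end{equation}
By regularity this holds for Borel sets too.
\smallskip

\noindent{\bf 2.}\,\,Let $\Sigma_0$ be the set of $p$ such that $\hat\nu(B(p,r))>0$ for all $r>0$. By (\ref{ball}) and regularity, $\hat\nu(B(p,r))=\inf\{\hat\nu(\cA^t)\,|\,\,\cA\in p,\ t>r\}$. This is upper semicontinuous in $p$, so $\Sigma_0$ is Borel. We claim that $\hat P(\Sigma_0)=\I$.

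If not, there are $r>0$ and a compact set $E$ with $\hat P(E)\ne0$ and $\hat\nu(B(p,r))=0$ for all $p\in E$. Given $\varepsilon>0$, partition $E$ into finitely many Borel sets $E_j\subseteq\cA_j$ with $\hat\nu(\cA_j^r)<\varepsilon$. The map
$$\Phi_\varepsilon(T)=\sum_j\hat P(\cA_j^r)\,T\,\hat P(E_j)$$
is an orthogonal projection in the Hilbert--Schmidt class. For $T=(\cdot,v)u$ we have $\|\Phi_\varepsilon(T)\|_2\leqslant\|v\|\max_j\|\hat P(\cA_j^r)u\|$, which tends to $0$ with $\varepsilon$. So $\Phi_\varepsilon\to0$ strongly.

For $\rho\leqslant r$, let $T_\rho$ be as in item 3. The operator $T_\rho\hat P(E)$ is Hilbert--Schmidt by the bound on $N$, and it is fixed by every $\Phi_\varepsilon$. Thus it is zero. Letting $\rho\to0$ gives $\hat P(E)=0$, a contradiction.
\smallskip

\noindent{\bf 3.}\,\,Let $X$ be the quotient of $\Sigma_0$ by the relation $d=0$. It is separable, since balls have positive measure. A $d$-Cauchy sequence in $\Sigma_0$ converges in $d$ to any of its cluster points in $\Sigma$, by lower semicontinuity. Such a point lies in $\Sigma_0$, so $X$ is complete. The quotient map is Borel by (\ref{ball}). Let $P$ be the image of $\hat P$. It has full support, and (\ref{speed}) gives unit speed. Locality follows from $Lu=\lim_{t\to0}2t^{-2}(u-C(t)u)$. This proves (i).

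Let $K_\cA$ be the closure of the image of $\cA\cap\Sigma_0$. If $q\in\Sigma_0$ is at distance less than $t$ from $K_\cA$, then $\cA^t\in q$ by (\ref{ball}). Hence $P(\{\dist(\cdot,K_\cA)<t\})\cH\subseteq\cA^t$. Conversely, $\cA\subseteq P(K_\cA)\cH$, so by (i) the left side contains $\cA^s$ for all $s<t$. Now (\ref{infl}) gives (ii).
\smallskip

\noindent{\bf 4.}\,\,Let $X$ be compact. For a closed nonempty $K\subseteq X$ put $\alpha_K(t)=P(\{\dist(\cdot,K)<t\})\cH$. Since $P$ has full support, $\alpha_K\leqslant\alpha_{K'}$ if and only if $K\subseteq K'$.

Suppose that a net of functions $t\mapsto\cA_j^t$ has a nonzero limit. Along a subnet, $K_{\cA_j}\to K$ in the Hausdorff sense. The limit lies between $\alpha_K(t)$ and $\alpha_K(t+0)$, so it equals $\alpha_K$ off a countable set.

On the other hand, let $x\in X$ be the class of $p$. The nonempty compact sets $K_\cA$, $\cA\in p$, decrease. A point $q$ lying in all of them has $\cA^t\in q$ for all $\cA\in p$ and $t>0$, so $d(p,q)=0$. Thus $K_\cA\to\{x\}$, and the decreasing net $\cA^t$, $\cA\in p$, has the limit $\alpha_{\{x\}}$. Hence the atoms are exactly the functions $\alpha_{\{x\}}$. By full support, the interaction time of $\alpha_{\{x\}}$ and $\alpha_{\{y\}}$ is $d(x,y)$.\,\,$\square$

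\section{Recognition of manifolds}
\subsection{Abstract operators and minimal Laplacians}
{\bf 11. Abstract operators.}\,\,The pair $(X,P)$ that Theorem \ref{T2} assigns to $\fL_{L_0}$ is called the {\it wave model} of $L_0$. If infinite distances occur, we replace $d$ by $\min(d,1)$ when applying Sections 1 and 2. This keeps the unit speed and does not change $\hn$, $\Lip$ or the tangent spaces. Put $\vol L_0:=\vol X$. Like $n$ and $V$, this number depends only on the unitary equivalence class of $L_0$. Combining Theorems \ref{T1} and \ref{T2}, we obtain the recognition theorem.

\begin{theorem}\label{T3}
Let $\fL_{L_0}$ be commutative, and let the Friedrichs extension $L$ of $L_0$ satisfy $(\ref{W})$. Then $\vol L_0\leqslant V$.

\noindent{\rm(i)} If $V<(1+\delta_n)\vol L_0$, then $n$ is an integer and the wave model contains an $n$-rectifiable set of positive volume.

\noindent{\rm(ii)} If $V=\vol L_0$, then the carrier $Y$ is an $n$-rectifiable metric space with Euclidean tangent spaces a.e. Apart from a summand concentrated on an $\hn$-null set, $\cH$ is the space $\int_Y^\oplus{\mathbb C}^{m(x)}d\hn(x)$. On this space $[[L,f],f]=-2|\nabla f|^2$ for all $f\in\Lip$.
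\end{theorem}

The same statement holds for any other commutative wave lattice of $L$. An example is the lattice generated by waves sent from patches of the boundary, which is the one available from boundary spectral data \cite[item 31]{B}.
\bigskip

\noindent{\bf 12. Minimal Laplacians.}\,\,Let $\Omega$ be a smooth compact connected Riemannian $n$-manifold with boundary $\Gamma\ne\emptyset$, and let $L_0=-\Delta|_{H^2_0(\Omega)}$. By Weyl's theorem, (\ref{W}) holds with $V$ equal to the Riemannian volume.

We use the following facts \cite[Example 7 and Propositions 14, 15]{B}. If an open set $A$ has a boundary of measure zero, so does its $t$-neighborhood $A^t$. As a consequence of Tataru's unique continuation theorem, $L_2(A)^t=L_2(A^t)$ and $\cU^t=L_2(\Gamma^t)$. Thus each $\cA\in\fL_{L_0}$ equals $L_2(A)$ for such an $A$, and $\fL_{L_0}$ is commutative. Put $\supp\cA:=\overline A$. The manifold is {\it simple} in the sense of \cite{B} if these supports include a base of neighborhoods of every point.

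A {\it submetry} is a map of metric spaces that takes each closed ball onto the closed ball of the same radius about the image of the center. We call a submetry defined on $\Omega$ {\it admissible} if $\Gamma$ is a union of its fibers.

\begin{theorem}\label{T4}
The wave model of $L_0$ is compact, so that $X=\Omega_{L_0}$. There is an admissible submetry $\pi:\Omega\to\Omega_{L_0}$ which is constant on the fibers of every admissible submetry, and $P(E)$ is multiplication by the indicator of $\pi^{-1}(E)$. The following are equivalent:

\noindent{\rm(a)} $\Omega$ is simple;

\noindent{\rm(b)} every admissible submetry is injective;

\noindent{\rm(c)} $\hn(\Omega_{L_0})=V$.

\noindent In this case $\pi$ is an isometry, $m=1$ and $\vol L_0=V$.
\end{theorem}
{\bf Proof.}\,\,For $p\in\Sigma$, the compact set $F_p=\bigcap_{\cA\in p}\supp\cA$ is nonempty. Since $\dist(\cA,\cB)$ is the distance between the supports, compactness gives $d(p,q)=\dist(F_p,F_q)$. By (\ref{ball}), $\hat P(B(p,r))$ is multiplication by the indicator of $\{\dist(\cdot,F_p)\leqslant r\}$. In particular $\Sigma_0=\Sigma$.

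For $x\in\Omega$, the elements of $\fL_{L_0}$ whose support contains a neighborhood of $x$ form a filter. Extend it to an ultrafilter $p$. Then $x\in F_p$, because $x\notin\supp\cA$ implies $\cA^\perp\in p$. Let $\pi(x)$ be the class of $p$. Any $q$ with $x\in F_q$ has the same class, so $\pi$ is well defined and onto.

If $t>d(p,q)$ and $\cB\in q$, then $\cB^t\in p$, and so $\dist(x,\supp\cB)\leqslant t$. Hence $\dist(x,F_q)\leqslant d(p,q)$. The reverse inequality holds since $x\in F_p$. Thus
$$d(\pi(x),q)=\dist(x,F_q)\qquad(x\in\Omega,\ q\in\Sigma).$$
It follows that $\pi$ is a submetry whose fibers are the sets $F_q$, and that $X$ is compact. The formula for $P$ holds for balls, and hence for all Borel sets.

If $x\in\supp\cA$, then $\cA^t\in p$ for all $t>0$, so $F_p\subseteq\supp\cA$. Thus all supports are unions of fibers, and so is $\Gamma=\bigcap_{t>0}\supp\cU^t$. Now let $\pi'$ be any admissible submetry. Complements, closures and metric neighborhoods of unions of $\pi'$-fibers are again such unions. Hence all supports, and therefore all $F_p$, are unions of $\pi'$-fibers. So $\pi$ is constant on the fibers of $\pi'$.

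Consequently (b) means that $\pi$ is injective. This follows from (a), since supports are unions of fibers. Conversely, if $\pi$ is injective, it is an isometry, which gives (c) and the last assertion. Also the supports of the elements of $p$ then shrink to $x$, and their small inflations give (a). Finally, suppose that $\pi(x)=\pi(y)$ with $x\ne y$. Small disjoint balls about $x$ and $y$ have the same image, so $X=\pi(\Omega\setminus B(y,r))$. As $\pi$ is $1$-Lipschitz, $\hn(X)<V$, and (c) fails.\,\,$\square$
\medskip

Condition (c) involves $L_0$ only. So simplicity can be read from the operator, and a simple manifold is determined by its minimal Laplacian among {\it all} compact manifolds with boundary.

\subsection{Comments}
{\bf 13. Three conjectures.}\,\,In items 29 and 31 of \cite{B} it is conjectured that a compact manifold without symmetries is simple, and that in general $\Omega_{L_0}$ is the orbit space of the isometry group. Both statements fail. Let $\Omega$ be a small geodesic ball $B(o,R)$ in any Riemannian manifold of dimension $n\geqslant2$. The function $\dist(o,\cdot)$ is an admissible submetry onto $[0,R]$. Since $\dist(\cdot,\Gamma)=R-\dist(o,\cdot)$ is constant on the fibers of $\pi$, Theorem \ref{T4} gives $\Omega_{L_0}=[0,R]$. Yet the ball may have a trivial isometry group, or a finite nontrivial one.

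Item 35 of \cite{B} conjectures that $\Omega_{L_0}$ is never empty. Theorem \ref{T2} confirms this when the wave model exists and is compact. In general it is false. Let $\cH=L_2(\{0<x<y,\ 1<y<2\})$, and let $L_0$ be the direct integral over $y$ of the minimal operators $-d^2/dx^2$ on $(0,y)$. Solving the wave equation for each $y$, we find $\cU^t=L_2(\{\min(x,y-x)<t\})$ and
$$((\cU^t)^\perp)^{2}=L_2(\{y>2t\}),\qquad\tfrac12\leqslant t\leqslant1,$$
where the exponent denotes inflation for time $2$. So $\fL_{L_0}$ contains $\cH_J=L_2(\{y\in J\})$ for every interval $J$. The projection onto $\cH_J$ commutes with $L$ and with all projections of the lattice, and $(\cA\cap\cH_J)^t=\cA^t\cap\cH_J$. Hence the closure from item 9 contains, along with any $\alpha$, the function $\alpha\cap\cH_J$. If $0\ne u\in\alpha(t)$, choose $J$ so that the projection of $u$ onto $\cH_J$ is neither $0$ nor $u$. Then $0<\alpha\cap\cH_J<\alpha$. So there are no atoms.
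\bigskip

\noindent{\bf 14. Remarks.}

{\bf 1.}\,\,Consider a strongly local regular Dirichlet form whose intrinsic metric is complete and induces the given topology. Its generator has unit speed \cite{Stu,Sik}. If the reference measure is equivalent to $\hn$, then Theorem \ref{T1} says that the classical formula $N(\lambda)\sim\omega_n(2\pi)^{-n}\hn(X)\lambda^n$ can hold only when $n$ is an integer and $X$ is rectifiable with Euclidean tangent spaces.
\smallskip

{\bf 2.}\,\,The conclusions of Theorem \ref{T1}(ii) cannot be extended to all points. Equality holds for the Laplacian on the surface of a cube, which is not smooth. It also holds, with $n=2$, for the direct sum of the Dirichlet Laplacians of a disk and an interval. So the summand concentrated on a null set may be present.
\bigskip

\noindent{\bf 15. Open questions.}\,\,The constant $\delta_n$ comes from a compactness argument, and we know neither its best value nor the extremal spaces. We also do not know whether finer eigenvalue asymptotics force the carrier to be smooth away from a small set. Finally, an analog of Theorem \ref{T2} for noncommutative wave lattices is still missing.

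\noindent{\bf Key words:} Weyl's law, finite propagation speed, Hausdorff measure, rectifiability, wave spectrum, functional model, submetry
\smallskip

\noindent{\bf MSC:} 35P20, 28A75, 47A46, 47B25, 35R30, 53C23.

\end{document}
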